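\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bi}{{\bf i}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bb}{{\bf b}}
\newcommand{\bc}{{\bf c}}
\newcommand{\bd}{{\bf d}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gr}{\operatorname{gr}}

\title{Positivity of Littlewood-Richardson coefficients for all Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
The nil-Hecke algebra attaches equivariant Littlewood-Richardson coefficients to every Coxeter group. We prove that they are always polynomials in the simple roots with nonnegative coefficients. This extends the positivity theorems of Kleiman, Kumar-Nori and Graham to groups which have no flag variety, and it gives a uniform algebraic proof of those theorems. The main step is a version of the Hodge-Riemann relations for triple intersections of Schubert classes.
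\end{abstract}

\section{introduction}

Kostant and Kumar \cite{KK86} showed that the structure constants $p^w_{u,v}$ of the equivariant cohomology of a flag variety can be read off from the coproduct of the nil-Hecke algebra. These Littlewood-Richardson coefficients are nonnegative when $\ell(w)=\ell(u)+\ell(v)$, by Kleiman's transversality theorem \cite{Kle74} in finite type and by Kumar and Nori \cite{KN98} for Kac-Moody groups. Graham \cite{Gra01} proved that in general they are nonnegative combinations of monomials in the simple roots. All of these proofs move cycles with a group action.

The nil-Hecke algebra makes sense for every Coxeter group, but it presents $p^w_{u,v}$ as a sum of Bott-Samelson structure constants of both signs. Lee \cite{Lee16} expressed the Chern-Schwartz-MacPherson (CSM) classes of Schubert cells through sums of the same kind, the leading ones being the $p^w_{u,v}$, and remarked that this description does not explain their signs. Berenstein and Richmond \cite{BR15} studied $p^w_{u,v}$ for arbitrary Coxeter groups. They proved nonnegativity algebraically when the Cartan matrix satisfies $a_{ij}a_{ji}\geq 4$ for all $i,j$, so that there are no braid relations. In type $A$ there is a proof by representation theory \cite{Wat15}, and there are Hodge-theoretic proofs which also apply to matroids \cite{LS26,Li26}. To our knowledge, positivity has been open for general non-crystallographic groups. The analogous problem for Kazhdan-Lusztig polynomials was solved by Elias and Williamson \cite{EW14}.

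Our first main theorem settles the problem.

\begin{thm}\label{main1}
Let $W$ be any Coxeter group, with any real Cartan matrix as in Section 2. For all $u,v,w\in W$, the coefficient $p^w_{u,v}$ is a polynomial in the simple roots with nonnegative coefficients. In particular, $p^w_{u,v}\geq 0$ when $\ell(w)=\ell(u)+\ell(v)$.
\end{thm}

To prove it we construct a filtered vector space $E^w_{u,v}$ with a family of symmetric forms $q_\tau$, $\tau>0$. It replaces the equivariant intersection cohomology of the intersection of a Bott-Samelson variety with two opposite Schubert varieties. Theorem \ref{main1} follows from the degree zero part of our second main theorem.

\begin{thm}\label{main2}
The forms $q_\tau$ on $E^w_{u,v}$ satisfy the Hodge-Riemann relations for all $\tau>0$. (The precise statement is Theorem \ref{triple}.)
\end{thm}

For large $\tau$ this is a local statement at the torus fixed points. As $\tau$ decreases, we show that a first failure of the relations for $(u,v)$ would force a failure for a shorter pair or in a lower degree. This argument takes the place of transversality, and it reduces the problem to $u=v=e$.

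We use several ideas from earlier work. The sheaves in Section 5 are those of Braden and MacPherson \cite{BM01} for the reversed Bruhat order, with translation functors as in \cite{Fie08}; see also \cite{Dye95}. Theorem \ref{local} is a counterpart of Williamson's local Hodge theory \cite{Wil16} for this order. The induction on divisors in Section 4 goes back to McMullen \cite{McM93}. Lemmas \ref{convex} and \ref{norm} are elementary versions of convexity and descent phenomena from the theory of nilpotent orbits \cite{CKS87,KaKa87}, a theory which also underlies \cite{LS26}. The only Hodge-theoretic result that we quote is the dihedral case of \cite{EW14}.

Section 2 fixes notation, and Section 3 collects the linear algebra. Section 4 treats Bott-Samelson rings, and Section 5 treats opposite Schubert sheaves. In Section 6 we combine them and prove both theorems. Section 7 comments on CSM classes.

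\section{The nil-Hecke algebra}

Let $W$ be a Coxeter group with generators $s_i$, indexed by a finite set $I$, and let $m_{ij}$ be the order of $s_is_j$. A \emph{Cartan matrix} for $W$ is a real matrix with $a_{ii}=2$ such that, for $i\neq j$,
\begin{itemize}
\item $a_{ij}\leq0$, with equality if and only if $m_{ij}=2$;
\item $a_{ij}a_{ji}=4\cos^2(\pi/m_{ij})$ if $m_{ij}<\infty$, and $a_{ij}a_{ji}\geq4$ if $m_{ij}=\infty$;
\item $a_{ij}=a_{ji}$ if $m_{ij}$ is odd.
\end{itemize}
For example, one may take $a_{ij}=-2\cos(\pi/m_{ij})$. Let $V$ be a finite-dimensional real vector space with linearly independent $\alpha_i\in V$ and linearly independent $\alpha_i^\vee\in V^*$ satisfying $\langle\alpha_j,\alpha_i^\vee\rangle=a_{ij}$. The group acts by $s_i\lambda=\lambda-\langle\lambda,\alpha_i^\vee\rangle\alpha_i$. Fix $\rho\in V$ with $\langle\rho,\alpha_i^\vee\rangle=1$ for all $i$.

We use the standard properties of roots and of the Bruhat order \cite{BB05}. The root $y\alpha_i$ and the coroot $y\alpha_i^\vee$ are positive if $ys_i>y$ and negative otherwise. Positive roots $\beta$ correspond bijectively to reflections $s_\beta$, and distinct positive roots are not proportional.

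Let $S$ be the symmetric algebra of $V$, with $V$ in degree one. Let $S_+$ be the ideal generated by $V$, and let $Q$ be the fraction field. The elements $A_i=\alpha_i^{-1}(s_i-1)$ of $Q\rtimes W$ satisfy the braid relations. Their products $A_w$ along reduced words form an $S$-basis of the nil-Hecke algebra $\mathbb A$ \cite{KK86,BR15}. With the coproduct $\Delta(fy)=fy\otimes y$, the Littlewood-Richardson coefficients are the polynomials in the $\alpha_i$ defined by
$$\Delta(A_w)=\sum_{u,v}p^w_{u,v}A_u\otimes A_v.$$

Define $\sigma_u(y)\in S$ by $y=\sum_u\sigma_u(y)A_u$. It is homogeneous of degree $\ell(u)$, it vanishes unless $y\geq u$, and
\begin{equation}\label{sigma}
\sigma_u(u)=\prod_{\beta>0,\ u^{-1}\beta<0}\beta,\qquad \sigma_u(s_\beta y)\equiv\sigma_u(y)\pmod\beta .
\end{equation}
The congruence holds because $s_\beta-1\in\beta\mathbb A$.

Let $\bi=(i_1,\ldots,i_n)$ be a word and $J\subset[n]$. Let $y_j(J)$ be the ordered product of the $s_{i_l}$ with $l\in J$ and $l\leq j$. Put
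$$y(J)=y_n(J),\qquad e_J=\prod_{j=1}^n\bigl(-y_j(J)\alpha_{i_j}\bigr).$$
Expanding the product gives $A_{i_1}\cdots A_{i_n}=\sum_Je_J^{-1}y(J)$. Hence, if $\bi$ is a reduced word for $w$,
\begin{equation}\label{formula}
p^w_{u,v}=\sum_{J\subset[n]}\frac{\sigma_u(y(J))\,\sigma_v(y(J))}{e_J}.
\end{equation}

\section{Polarized forms}

Let $E$ be a finite-dimensional real vector space with an exhaustive filtration $0=F_{-1}\subset F_0\subset F_1\subset\cdots$ and a symmetric form $q$. Put $P_k=F_k\cap F_{k-1}^\perp$. We call $q$ \emph{regular} if it is nondegenerate on every $F_k$. We call it \emph{polarized up to degree $k$} if $(-1)^jq$ is positive definite on $P_j$ for all $j\leq k$, and \emph{polarized} if this holds for all $k$. This is our form of the Hodge-Riemann relations.

If $q$ is polarized up to degree $k$, then $F_k$ is the orthogonal sum of $P_0,\ldots,P_k$. Thus $(-1)^kq$ defines a Euclidean norm on $\gr_kE\cong P_k$, which depends continuously on $q$. The following facts are immediate.
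\begin{itemize}
\item[(F1)] Being polarized is an open condition on the form and the flag. It is locally constant among regular forms, since it depends only on the signatures of the $q|_{F_k}$.
\item[(F2)] Tensor products of regular (polarized) forms are regular (polarized). Raising the filtration by $j$ and multiplying $q$ by a scalar of sign $(-1)^j$ also preserves both properties.
\item[(F3)] If $q$ is a limit of polarized forms and is polarized up to degree $k-1$, then $(-1)^kq\geq0$ on $P_k$. If it is not polarized up to degree $k$, then $F_k\cap F_k^\perp\neq0$.
\end{itemize}

\begin{lemma}\label{split}
Let $E=E_1\oplus\cdots\oplus E_m$ be filtered, and let $q_j$ be a form on $E_j$. Let $F_kE_j$ consist of the $j$-th components of the elements of $F_k$ whose earlier components vanish. If every $q_j$ is polarized, then so is $\sum\kappa_jq_j$ when all $\kappa_j>0$ and all ratios $\kappa_{j+1}/\kappa_j$ are small.
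\end{lemma}
\begin{proof}
Scaling $E_j$ by $\sqrt{\kappa_j}$ turns the form into $\sum q_j$. As the ratios tend to zero, the rescaled $F_k$ converges to $\bigoplus_jF_kE_j$. Now apply (F1).
\end{proof}

\begin{lemma}\label{norm}
Let $(E,q)$ and $(\tilde E,\tilde q)$ be polarized. Let $r:\tilde E\to E$ and $g:E\to\tilde E$ be adjoint maps with $r(\tilde F_k)=F_k$ and $g(F_k)\subset\tilde F_{k+1}$ for all $k$. Suppose that $rg$ is a scalar $c>0$. Then every $a\in\gr_kE$ has a preimage $b\in\gr_k\tilde E$ with $c|b|^2\leq|a|^2$.
\end{lemma}
\begin{proof}
Let $\bar r$ be the induced map on $\gr_k$, and let $a\in P_k$. Since $ga$ is orthogonal to $\tilde F_{k-1}$, we have $ga=a'+a''$ with $a'\in\tilde P_k$ and $a''\in\tilde P_{k+1}$. Adjointness gives $a'=\bar r^*a$ and
$$c|a|^2=(-1)^k\tilde q(ga,ga)=|a'|^2-|a''|^2\leq|\bar r^*a|^2.$$
So $\bar r\bar r^*\geq c$, and we may take $b=\bar r^*(\bar r\bar r^*)^{-1}a$.
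\end{proof}

Now let $H$ be a finite-dimensional commutative filtered algebra with a linear form $\int$. For $L\in F_1$, put $q_L(a,b)=\int e^Lab$. We call $L$ \emph{regular} or \emph{polarizing} if $q_L$ is regular or polarized.

\begin{lemma}\label{convex}
Every connected component $\cK$ of the set of polarizing elements is convex. Consequently, a relatively open convex subset of $\overline{\cK}$ which contains a regular element lies in $\cK$.
\end{lemma}
\begin{proof}
Let $D_k(L)$ be the determinant of $q_L$ in a fixed basis of $F_k$. Let $L$ be polarizing, let $\Pi$ be the $q_L$-orthogonal projection to $F_k$, and let $\eta\in F_1$. Then $D_k(L+\tau\eta)=D_k(L)\det(\Pi e^{\tau\eta}|_{F_k})$. The second derivative of $\log|D_k(L+\tau\eta)|$ at $\tau=0$ is therefore
$$\operatorname{tr}\bigl(\Pi\eta(1-\Pi)\eta\Pi\bigr)=\sum_a\frac{q_L\bigl((1-\Pi)\eta a,(1-\Pi)\eta a\bigr)}{q_L(a,a)},$$
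where $a$ runs over an orthogonal basis of $P_k$. This is at most zero, because $(1-\Pi)\eta a\in P_{k+1}$. So on a segment contained in $\cK$, the function $|D_k|$ is bounded below by the smaller of its values at the endpoints.

Fix $L_0\in\cK$. The set of $L\in\cK$ with $[L_0,L]\subset\cK$ is open. It is closed in $\cK$ by this bound and (F1), so it equals $\cK$. For the last assertion, a regular element of $\overline\cK$ lies in $\cK$ by (F1). Every point of the given subset is a proper convex combination of this element and a point of $\overline\cK$.
\end{proof}

\begin{lemma}\label{base}
Let $H=\R[h]/(g)$, where $g$ is monic of degree $d+1$ with only real roots. Filter $H$ by degree, and let $\int$ be the coefficient of $h^d$ in the basis $1,h,\ldots,h^d$. Then $\mu h$ is polarizing for all $\mu>0$.
\end{lemma}
\begin{proof}
Suppose that $f\neq0$ is in the radical of $q_{\mu h}|_{F_k}$, where $k\leq d$. Then $fe^{\mu h}-f_1$ vanishes at the $d+1$ roots of $g$, counted with multiplicity, for some $f_1$ of degree less than $d-k$. Differentiating $d-k$ times contradicts Rolle's theorem. So $\mu h$ is always regular.

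By (F1) we may now assume that $g$ has distinct roots $t_0>\cdots>t_d$ and that $\mu$ is large. Then $\int f=\sum_jf(t_j)/g'(t_j)$, and $g'(t_j)$ has sign $(-1)^j$. The basis $\prod_{l<j}(h-t_l)$ shows that the point $t_j$ has filtration degree $j$ in the sense of Lemma \ref{split}, and that lemma applies.
\end{proof}

\section{Bott-Samelson rings}

Extend the $\alpha_i$ to a basis of $V$. A \emph{base} is a quotient $R=\bigotimes_i\R[\alpha_i]/(g_i)$ of $S$, where each $g_i$ is monic of degree $d_i+1$ with only real roots and the extra basis vectors map to zero. It carries the product $\int_R$ of the linear forms in Lemma \ref{base}.

Let $\T$ be a tree with root $0$ and $n$ edges labelled by $I$. Take one copy $S^{(p)}$ of $S$ for each vertex $p$. Let $B_\T$ be their tensor product modulo the relations $f^{(p)}=f^{(p')}$, for every edge $pp'$ with label $i$ and every $f\in S^{s_i}$. We regard it as an algebra over $S=S^{(0)}$. A word $\bi$ is viewed as a path with vertices $0,\ldots,n$, so that $B_\bi$ is the usual Bott-Samelson bimodule.

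Adding a leaf $p$ along an edge labelled $i$ gives a free extension with basis $1,\alpha_i^{(p)}$. Applying $A_i$ to the new factor is a linear form on this extension, and it defines a perfect pairing. Composing these forms gives an $S$-linear map $B_\T\to S$. For a word, this map is
\begin{equation}\label{loc}
f\mapsto\sum_J f_J/e_J,
\end{equation}
where $f\mapsto f_J$ is the ring homomorphism with $(\lambda^{(j)})_J=y_j(J)\lambda$.

Let $H_\T=R\otimes_SB_\T$, filtered by degree, and let $\int:H_\T\to\R$ be the composite with $\int_R$. Put $d=n+\sum d_i$. The algebra $\gr H_\T$ satisfies Poincar\'e duality in degree $d$, so the orthogonal of $F_k$ for the form $\int ab$ is $F_{d-1-k}$. Hence
\begin{equation}\label{regular}
L\text{ is regular}\iff e^LF_k\cap F_{d-1-k}=0\text{ for all }k.
\end{equation}
Put $\lambda_p=\rho^{(0)}-\rho^{(p)}$ and
$$\cA_\T=\Bigl\{\sum_i\mu_i\alpha_i+\sum_{p\neq0}c_p\lambda_p\ :\ \mu_i>0,\ c_p>0\Bigr\}\subset F_1H_\T.$$

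\begin{thm}\label{chain}
For every base $R$ and every word $\bi$, all elements of $\cA_\bi$ are polarizing.
\end{thm}

Call a word \emph{dihedral} if it is a single letter, or if it alternates between two letters $i,j$ and has length at most $m_{ij}<\infty$. We quote the following rank two case of \cite{Soe07} and \cite[Theorems 1.1 and 1.3]{EW14}. Here gradings are centered at zero.
\begin{itemize}
\item[(D)] Let $\bd$ be a dihedral word with product $x$. The bimodule $B_\bd$ is the direct sum of the indecomposable Soergel bimodule $B_x$, which depends only on $x$, and of unshifted direct summands of bimodules $B_{\bd'}$ for shorter dihedral words $\bd'$. Right multiplication by $\rho$ satisfies hard Lefschetz on $\R\otimes_SB_\bd$.
\end{itemize}
This applies to our $V$, which is the sum of the reflection representation of $\langle s_i,s_j\rangle$ and a trivial representation.

\begin{lemma}\label{small}
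Let $\T'$ be obtained by attaching to a vertex of $\T$ a path of dihedral type $\bd$ with endpoint $p$. If $L\in H_\T$ is regular, then $L+\epsilon\lambda_p\in H_{\T'}$ is regular for small $\epsilon>0$. If $L$ is polarizing and $\bd$ is a single letter, then $L+\epsilon\lambda_p$ is polarizing. The bound on $\epsilon$ is locally uniform in $L$.
\end{lemma}
\begin{proof}
We have $H_{\T'}=H_\T\otimes_SB_\bd$. Let $l$ be the length of $\bd$, and scale each element $b$ of a homogeneous $S$-basis of $B_\bd$ by $\epsilon^{\deg b-l/2}$. As $\epsilon\to0$, the form $q_{L+\epsilon\lambda_p}$ then converges to $q_L\otimes q_\xi$ on $H_\T\otimes(\R\otimes_SB_\bd)$, where $\xi=-\rho^{(p)}$. By (D), the second factor is a direct sum of centered cyclic $\R[\xi]$-modules. So $\xi$ is regular, by (\ref{regular}) and Lemma \ref{base}. For a single letter the second factor is $\R[\xi]/(\xi^2)$ with $\int\xi=1$, so $\xi$ is polarizing. Now use (F1) and (F2).
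\end{proof}

We single out a component $\cK_\T$ of the polarizing set. For the one-vertex tree it is the component containing $\cA_\T$, which exists by Lemma \ref{base}. If $p$ is a leaf of $\T$, it is the component containing $L+\epsilon\lambda_p$ for $L\in\cK_{\T-p}$ and small $\epsilon>0$. This does not depend on $p$. Indeed, for two leaves $p,p'$ and $L\in\cK_{\T-p-p'}$, the same rescaling shows that $L+\epsilon\lambda_p+\epsilon'\lambda_{p'}$ is polarizing for all small $\epsilon,\epsilon'>0$. By construction,
\begin{equation}\label{K}
\cA_\T\cap\cK_\T\neq\emptyset,\qquad \cK_{\T_1}\subset\overline{\cK_\T}\quad\text{for every rooted subtree }\T_1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{chain}]
We prove $\cA_\bi\subset\cK_\bi$ by induction on the length $n$. By (\ref{K}) and (F1), it is enough to show that all elements of $\cA_\bi$ are regular.

\emph{Case 1: $\bi=\ba jj\bb$.} Then $B_\bi=B_\T$, where $\T$ is the union of the paths $\ba j\bb$ and $\ba j$ along $\ba$. The set $\cA_\T$ lies in the convex hull of $\cA_{\ba j\bb}\cup\cA_{\ba j}$. By induction, (\ref{K}) and Lemma \ref{convex}, it lies in $\cK_\T$. By (\ref{regular}), its elements are regular for $\bi$ as well.

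\emph{Case 2: $\bi$ is not reduced.} Applying the exchange property to the shortest nonreduced prefix, we can reach Case 1 by braid moves which do not involve the last letter. So assume that $\bi=\ba\bc\bb$ with $\bb$ nonempty, that $\bc\to\bc'$ is a braid move, and that the claim holds for $\ba\bc'\bb$.

For a dihedral word $\bd$, define $\cA^\circ_{\ba\bd\bb}$ like $\cA_{\ba\bd\bb}$, but with $c_p=0$ at the interior vertices of $\bd$. It contains a regular element by Lemma \ref{small}. Hence, by Lemma \ref{convex},
\begin{equation}\label{face}
\cA_{\ba\bd\bb}\subset\cK_{\ba\bd\bb}\quad\Longrightarrow\quad\cA^\circ_{\ba\bd\bb}\subset\cK_{\ba\bd\bb}.
\end{equation}
This also holds with $\bb$ omitted. The elements of $\cA^\circ_{\ba\bd\bb}$ act on $H_\ba\otimes_SB\otimes_SB_\bb$ for any graded bimodule $B$. With centered gradings, condition (\ref{regular}) holds for a direct sum of bimodules if and only if it holds for each summand. By (\ref{face}), it holds for $B_{\bc'}$ and for all shorter dihedral words. By (D), it then holds for $B_\bc$. So all elements of $\cA^\circ_\bi$ are regular.

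Applying (\ref{face}) to the shorter word $\ba\bc$ and then adding the letters of $\bb$, we see that $\cA^\circ_\bi$ meets $\cK_\bi$. Hence $\cA^\circ_\bi\subset\cK_\bi$. Finally, $\cA_\bi$ lies in the convex hull of $\cA^\circ_\bi\cup\cA_{\ba\bc}$, and Lemma \ref{convex} applies.

\emph{Case 3: $\bi$ is reduced.} We use a second induction on $\dim R$. Put
$$X_j=-\tfrac12\bigl(\alpha_{i_j}^{(j-1)}+\alpha_{i_j}^{(j)}\bigr),\qquad h_i=\alpha_i-t_i,$$
where $t_i$ is a root of $g_i$. We have $h_i=0$ if $d_i=0$. Let $Y$ be one of the $X_j$, or one of the $h_i$ with $d_i>0$. There is a filtered quotient $H_\bi\to H_Y$, $a\mapsto a_Y$, with $\int Ya=\int a_Y$. For $X_j$ it identifies the vertices $j-1$ and $j$, and for $h_i$ it replaces $g_i$ by $g_i/h_i$. By induction, the image of $\cA_\bi$ in $H_Y$ is polarizing.

The identity $\lambda^{(j)}=(s_{i_j}\lambda)^{(j-1)}-\langle\lambda,\alpha_{i_j}^\vee\rangle X_j$ shows that $1$ and the elements $Y$ span $F_1$. It also gives
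$$\lambda_p=(\rho-s_{i_1}\cdots s_{i_p}\rho)+\sum_{j\leq p}\langle s_{i_{j+1}}\cdots s_{i_p}\rho,\alpha_{i_j}^\vee\rangle X_j.$$
Since $\bi$ is reduced, each $L\in\cA_\bi$ is a constant plus $\sum_Yb_YY$ with all $b_Y>0$.

Suppose that $a\neq0$ lies in the radical of $q_L|_{F_k}$. Then $a_Y\in P_k$ for every $Y$. If all $a_Y$ were zero, then $Ya=0$ for all $Y$, and so $H_\bi a=\R a$. Since $q_L(a,1)=0$, this would contradict the nondegeneracy of $q_L$ on $H_\bi$. Therefore
\begin{equation}\label{cross}
(-1)^kq_L(a,La)=\sum_Yb_Y|a_Y|^2>0.
\end{equation}

First suppose that $g_i=\alpha_i^{d_i+1}$ for all $i$. Then $H_\bi$ is graded, with Euler derivation $\mathsf e$. The equation $\int\mathsf e(e^La^2)=d\int e^La^2$ gives
$$q_L(a,La)=d\,q_L(a,a)-2q_L(a,\mathsf ea)=0.$$
This contradicts (\ref{cross}), so the claim holds for this base.

For a general base, replacing $L$ by $\tau L$ is equivalent, up to a positive factor in the form, to multiplying the roots of all $g_i$ by $\tau$. So $\tau L$ is polarizing for small $\tau>0$, by the graded case. Suppose that it first fails to be polarizing at $\tau_0$, and let $k$ be the lowest degree of failure. By (F3) there is $a\neq0$ in the radical of $q_{\tau_0L}|_{F_k}$. The square norm of its class in $\gr_k$ is positive for $\tau<\tau_0$ and vanishes at $\tau_0$. Its derivative at $\tau_0$ is $(-1)^kq_{\tau_0L}(a,La)$, which is positive by (\ref{cross}). This is impossible.
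\end{proof}

\section{Opposite Schubert sheaves}

\subsection{Pure sheaves}
Write $y\to x$ if $x=ys_\gamma>y$, and label this edge by the positive root $\gamma$. There are $\ell(x)$ edges into $x$. Let $\pi_x$ be the product of their labels, and let $C_x$ be the nonempty set of $t\in V^*$ which are positive on these labels.

A \emph{sheaf} $\cF$ consists of nonnegatively graded free $S$-modules $\cF_x$ of finite rank, together with a graded map $\phi_{xy}:\cF_x\to\cF_y/\gamma\cF_y$ for each edge. A \emph{section} over a subset of $W$ is a family $(a_x)$ with $\phi_{xy}a_x=a_y \bmod\gamma$ along the edges in that subset. Let $\Gamma(\cF)$ be the span of the homogeneous sections over $W$. Let $\cF^x$ be the kernel of
$$\cF_x\longrightarrow\bigoplus_{y\to x}\cF_y/\gamma\cF_y.$$
We call $\cF$ \emph{pure} if, for every $x$, the image of this map equals the image of the sections over $\{y:y<x\}$. In that case every element of a stalk, and every section over a finite lower Bruhat ideal, extends to $\Gamma(\cF)$.

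Define a pure sheaf $\cL^u$ as follows. Put $\cL^u_u=S$, and $\cL^u_x=0$ for $x\not\geq u$. For $x>u$, let $\cL^u_x$ be the minimal graded free cover of the image of the sections over $\{y:y<x\}$. Thus $(\cL^u)^x\subset S_+\cL^u_x$ for $x>u$. Any graded free cover is the sum of a minimal one and a free module in the kernel. By induction along the Bruhat order, every pure sheaf is therefore of the form
\begin{equation}\label{decomp}
\cF\cong\bigoplus_z\cL^z\otimes U_z
\end{equation}
with finite-dimensional graded vector spaces $U_z$.

Let $\nu_y$ be the automorphism of $S$ with $\nu_y(\lambda)=-y^{-1}\lambda$ for $\lambda\in V$. Let $\cO$ be the sheaf with all stalks $S$ and the obvious edge maps. By (\ref{sigma}), $\tilde\sigma_u=(\nu_y\sigma_u(y))_y$ is a section of $\cO$ with value $\pi_u$ at $u$. Since $\cO^x=\pi_xS$, these sections span the sections over any finite lower ideal. So $\cO$ is pure, and $\cO=\cL^e$.

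A \emph{form of weight $c$} on $\cF$ is a family of symmetric $S$-bilinear forms $\langle\,,\rangle_x:\cF_x\times\cF_x\to S$, homogeneous of degree $c$, such that $\langle a,b\rangle_x\equiv\langle\phi_{xy}a,\phi_{xy}b\rangle_y$ modulo $\gamma$ on each edge. If two such forms agree below $x$, their difference at $x$ is divisible by $\pi_x$. This gives the following rigidity property.
\begin{itemize}
\item[(R)] Two forms of weight $c$ which agree below $x$ agree on all homogeneous $a,b\in\cF_x$ with $\deg a+\deg b<\ell(x)-c$.
\end{itemize}

We give $\cL^u$ a form of weight $\ell(u)$ with $\langle1,1\rangle_u=\pi_u$. To define it at $x>u$, extend a homogeneous basis of $\cL^u_x$ to sections, pair them below $x$, and extend the results to $x$ by the purity of $\cO$. Let $1_u\in\Gamma(\cL^u)$ be a section of degree zero extending $1\in\cL^u_u$. Then
\begin{equation}\label{unit}
\langle1_u,1_u\rangle=\tilde\sigma_u,
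\end{equation}
because the difference is a section of $\cO$ of degree $\ell(u)$ which vanishes at all elements of length at most $\ell(u)$.

\subsection{Translation}
Fix a simple reflection $s$ with root $\alpha_s$, and let $\zeta$ be the section $\zeta_z=\nu_z(\alpha_s)$ of $\cO$. If $y<x=sy$ and $\gamma$ is the label of $y\to x$, then $\zeta_x=\gamma=-\zeta_y$. The other edges into $x$ are the edges $sz\to x$ with $z\to y$, and they have the same labels as the edges $z\to y$. In particular, $\pi_x=\gamma\pi_y$ and $C_x\subset C_y$.

For a pure sheaf $\cF$, define $\cG=\theta_s\cF$ by letting $\cG_y=\cG_x$ be the module of sections of $\cF$ over $\{y,x\}$. It is an extension of $\cF_x$ by $\gamma\cF_y$, so it is free. Each of its elements extends to $\Gamma(\cF)$: first match the value at $x$, and then correct by a multiple of $\gamma-\zeta$.

The edge map for $y\to x$ is reduction modulo $\gamma$. For any other edge $z'\to z$, with label $\gamma'$, we apply $\phi_{z,z'}$ and $\phi_{sz,sz'}$ to the two components. Here $\cG_{z'}/\gamma'$ embeds in $\cF_{z'}/\gamma'\oplus\cF_{sz'}/\gamma'$, since $\gamma'$ is not proportional to $\zeta_{z'}$. The map lands in $\cG_{z'}/\gamma'$ by the extension property just noted. A form of weight $c$ on $\cF$ gives a form of weight $c-1$ on $\cG$ by
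$$\langle a,b\rangle^{\cG}_z=\zeta_z^{-1}\bigl(\langle a_z,b_z\rangle_z-\langle a_{sz},b_{sz}\rangle_{sz}\bigr).$$

\begin{lemma}\label{theta}
The sheaf $\cG$ is pure. The maps of stalks
$$r:\cG_z\to\cF_z,\quad (a_z,a_{sz})\mapsto a_z,\qquad\qquad g:\cF_z\to\cG_z,\quad a\mapsto(\zeta_za,0)$$
are adjoint and satisfy $rg=\zeta_z$. Moreover, $r\Gamma(\cG)=\Gamma(\cF)$ and $g\Gamma(\cF)\subset\Gamma(\cG)$.
\end{lemma}
\begin{proof}
Over an $s$-stable subset, a section $a$ of $\cF$ gives the section $\delta(a)_z=(a_z,a_{sz})$ of $\cG$. Every section $\Phi$ of $\cG$ over this subset is $\delta(a)+\zeta\delta(b)$, where
$$\delta(a)_z=(\Phi_z+\Phi_{sz})/2,\qquad\delta(b)_z=(\Phi_z-\Phi_{sz})/2\zeta_z.$$
Here $b$ is a section because $\zeta_z$ is prime to the other labels at $z$. We have $r\Phi=a+\zeta b$ and $ga=\frac12(\zeta\delta(a)+\delta(\zeta a))$. This proves the assertions on $r$ and $g$.

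The sections $\delta(a)$ generate the stalks. For purity it remains to extend sections, which we do by induction on the coset $\{y,x\}$. The set $\Omega=[e,x]\setminus\{y,x\}$ is an $s$-stable lower ideal. A section over $\{z:z<y\}$ extends to $\Omega$ by induction, and then to $W$ by the formula above. Given a section $\Phi$ over $\{z:z<x\}=\Omega\cup\{y\}$, we may subtract a global section and assume $\Phi|_\Omega=0$. Then $\Phi_x=\Phi_y$ is an extension.
\end{proof}

\subsection{Local positivity}
Put $(a,b)_x=\langle a,b\rangle_x/\pi_x$, and let $\cF_x^\vee$ be the set of $a\in Q\otimes_S\cF_x$ with $(a,\cF_x)_x\subset S$. We always have $\cF^x\subset\cF_x^\vee$. For a graded free module $N$ and $t\in V^*$, let $N(t)$ be its fiber at $t$, filtered by the images of the elements of degree at most $k$. Then $\gr N(t)=N/S_+N$. We say that $\cF$ is \emph{positive at $x$} if
$$\cF_x^\vee=\cF^x\quad\text{and}\quad\cF_x(t)\text{ is polarized for all }t\in C_x.$$
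The first condition implies that the form at $x$ is nondegenerate. An orthogonal sum is positive if and only if its summands are.

\begin{thm}\label{local}
For every $u\in W$, the following hold.
\begin{enumerate}
\item[(a)] For $x>u$, the module $\cL^u_x$ is generated in degrees less than $(\ell(x)-\ell(u))/2$.
\item[(b)] The sheaf $\cL^u$ is positive at every $x$.
\item[(c)] If $su<u$, then $\theta_s\cL^u$ is an orthogonal sum $\bigoplus_{z\geq su}\cL^z\otimes U_z$. Here $U_{su}=\R$, the space $U_z$ is concentrated in degree $k_z=(\ell(z)-\ell(su))/2$, and its form is definite of sign $(-1)^{k_z}$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $su<u$, $\cF=\cL^u$ and $\cG=\theta_s\cF$. Decompose $\cG$ as in (\ref{decomp}), and give $U_z$ the form $(\,,)_z$. For $y=sx<x$, we prove the assertions on $U_y$ and $U_x$, together with (a) and (b) at $x$ for both $u$ and $su$. We use induction on $\ell(x)$, for all $s$ and $u$ at once. This covers (a) and (b), the case $x=e$ being trivial. Once the degrees are known, the orthogonality in (c) follows from (R), one vertex at a time.

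Let $\gamma$ be the label of $y\to x$, and put $N=\cG_y$. If $y\not\geq su$, all the stalks in question vanish. If $y=su$, then $N=S$ and $(1,1)_y=1$, and we go directly to Step 4. Otherwise put $d=\ell(x)-\ell(u)=\ell(y)-\ell(su)>0$. Write elements of $N$ as $b=(b_y,b_x)$, and define $\iota:\cF_y\to N$ by $\iota a=(-\gamma a,0)$. The normalized form on $N$ has degree $-d$ and satisfies
\begin{equation}\label{Nform}
(b,b')=(b_x,b'_x)_x-\gamma^{-1}(b_y,b'_y)_y,\qquad(\iota a,b)=(a,b_y)_y.
\end{equation}
We have $N/\iota\cF_y=\cF_x$, so $\iota$ is split injective. Since $y\neq u$, the module $\cF_y$ is generated in degrees at most $d/2-1$. The definition of the edge maps gives
\begin{equation}\label{costalk}
b\in\cG^y\ \Rightarrow\ b_y\in\cF^y,\qquad (0,c)\in\cG^y\ \Rightarrow\ c\in\cF^x\ \Rightarrow\ (0,c)\in\iota\cF_y+S_+N.
\end{equation}

By induction, $N'=\bigoplus_{z<y}\cL^z_y\otimes U_z$ is generated in degrees less than $d/2$. By (R) this sum is orthogonal. So $N'(t)$ is polarized for $t\in C_y$, and $N'^\vee=N'\cap\cG^y$. Since $N=N'+\cG^y$, we obtain an orthogonal decomposition $N=N'\oplus N''$ with $N''\subset\cG^y$. The form on $N''$ takes values in $S$.

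\emph{Step 1: the degrees at most $d/2$.} Fix $t\in C_x$. Let $0\neq a\in P_k\subset\cF_y(t)$, and suppose that the class of $\iota a$ in $\gr_{k+1}N(t)$ lies in $\gr N''(t)$. Write $\iota a=b'+b''$ with $b'\in N'(t)$ and $b''\in N''(t)$. Then $b'\in F_k$, and $b'$ is orthogonal to $F_{k-1}N'(t)$ by (\ref{Nform}). Hence
\begin{equation}\label{sign}
(-1)^{k+1}(b'',b'')=(-1)^k\gamma(t)(a,a)_y+(-1)^k(b',b')>0.
\end{equation}
Since $b''\in F_{k+1}N''(t)$, this forces $k+1\geq d/2$.

Suppose that $N''$ has a minimal homogeneous generator $b$ of degree less than $d/2$. Then $b_y\in\cF_y^\vee$ pairs to zero with the generators of $\cF_y$ for degree reasons, so $b_y=0$. By (\ref{costalk}), the class of $b$ comes from $\cF_y$, which we have just excluded. So $N''$ vanishes in degrees less than $d/2$.

Let $U$ be the space of $N''$-components of the $\iota a$ with $\deg a=d/2-1$; it is zero if $d$ is odd. By (\ref{sign}), it is definite of sign $(-1)^{d/2}$. Put $N_1=N'\oplus(S\otimes U)$. We obtain an orthogonal decomposition $N=N_1\oplus N_2$ with
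$$N_2\subset\cG^y,\qquad N_1^\vee\subset N_1\cap\cG^y,\qquad\iota\cF_y\subset N_1+S_+N.$$

\emph{Step 2: $N_2=0$.} The $N_1$-component of $\iota$ is split injective. So its transpose $N_1^\vee\to\cF_y^\vee$, which is $b\mapsto b_y$, is surjective. Given $b\in N_2$, choose $b'\in N_1^\vee$ with $b'_y=b_y$. By (\ref{costalk}), $b-b'\in N_1+S_+N$. Thus $N_2\subset N_1+S_+N$, and $N_2=0$ by Nakayama's lemma.

It follows that $U_y=U$ is as claimed and that $\cG$ is positive at $y$. It also follows that $\cF_x=N/\iota\cF_y$ is generated in degrees less than $d/2$.

\emph{Step 3: $\cF$ is positive at $x$.} If $c\in\cF_x^\vee$, then $(0,c)\in N^\vee=\cG^y$ by (\ref{Nform}). So $c\in\cF^x$ by (\ref{costalk}).

Let $t\in C_x$, so that $N(t)=\cF_y(t)\oplus\cF_x(t)$, and let $0\neq c\in P_k\subset\cF_x(t)$. Lift $c$ to $b=(a,c)\in F_kN(t)$. After changing $b$ by an element of $\iota F_{k-1}$, we may assume that $a\in P_k$. Then $b\in P_k$, and
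$$(-1)^k(c,c)_x=(-1)^k(b,b)+(-1)^k\gamma(t)^{-1}(a,a)_y>0.$$

\emph{Step 4: the sheaf $\cL^{su}$ at $x$.} We have $\cG_x=N$ with the same form $\langle\,,\rangle$ as at $y$. Moreover, $\cG^x=\gamma\cG^y$ and $\cG_x^\vee=\gamma\cG_y^\vee$. So $U_x=0$, and $\cG$ is positive at $x$. The module $\cG_x$ is generated in degrees less than $(\ell(x)-\ell(su))/2$, so its decomposition is orthogonal by (R). Its summand $\cL^{su}_x$ therefore satisfies (a) and (b).
\end{proof}

\section{Relationship between Bott-Samelson rings and opposite Schubert sheaves}

From now on, $f\in S$ acts on the stalk $\cF_y$ as $\nu_y(f)$, and we apply $\nu_y^{-1}$ to the values of the form at $y$. With this convention an edge $y\to s_\beta y$ has label $\beta$, the section $\zeta$ acts as $\alpha_s$, and (\ref{unit}) reads $\langle1_u,1_u\rangle_y=\sigma_u(y)$. By Theorem \ref{local}(b), the fiber $\cL^u_y(t)$ is polarized whenever $t$ is positive on all simple roots.

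Fix a reduced word $\bi$ of length $n$ for $w$. We say that $J'$ \emph{precedes} $J$ if $y_j(J')>y_j(J)$ at the first $j$ where the two subsets differ. Put
$$f^J=\prod_{j:\ y_j(J)\alpha_{i_j}>0}\tfrac12\Bigl(\alpha_{i_j}^{(j)}+y_j(J)\alpha_{i_j}\Bigr)\in B_\bi.$$
This element vanishes at all $J'$ preceding $J$. Its value $\varepsilon_J$ at $J$ is the product of the positive roots among the $y_j(J)\alpha_{i_j}$.

\begin{lemma}\label{divide}
Let $\beta$ be a positive root, let $y=y(J)$, and let $Y$ be the set of elements of $\{y,s_\beta y\}$ which are $\geq y$. Suppose that $f\in B_\bi$ vanishes at all $J'$ preceding $J$ with $y(J')\in Y$. Then $f_J$ is divisible by the power of $\beta$ occurring in $\varepsilon_J$.
\end{lemma}
\begin{proof}
We use induction on $n$. Let $\alpha=\alpha_{i_n}$, and let $\bi'$ be $\bi$ without its last letter. Suppose that $y\alpha\neq\pm\beta$, and write $y=y_{n-1}(J)z$. Then $y^{-1}\beta$ and $y_{n-1}(J)^{-1}\beta$ have the same sign. Apply the induction hypothesis to the image of $f$ under the map $B_\bi\to B_{\bi'}$ given by $\lambda^{(n)}\mapsto(z\lambda)^{(n-1)}$.

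Otherwise write $f=f_0+f_1\alpha^{(n)}$ with $f_0,f_1\in B_{\bi'}$. A subword of $\bi'$ with product in $\{y,s_\beta y\}$ has two extensions. The value of $f$ is that of $f_0-\beta f_1$ on the extension with the larger product, and that of $f_0+\beta f_1$ on the other one. If $y\alpha=-\beta$, apply the induction hypothesis to $f_0-\beta f_1$. If $y\alpha=\beta$, then the hypothesis applies to $f_1$. In this case the other extension of $J\cap[n-1]$ precedes $J$, so $f_J$ is the value of $2\beta f_1$.
\end{proof}

Let $\cF,\cF'$ be pure sheaves with forms, and put $\cH_y=\cF_y\otimes_S\cF'_y$. Let
$$M(\cF,\cF')\subset\bigoplus_J\cH_{y(J)}$$
be the graded $S$-module spanned by the elements $f\cdot a\otimes a'=(f_J\,a_{y(J)}\otimes a'_{y(J)})_J$, where $f\in B_\bi$, $a\in\Gamma(\cF)$ and $a'\in\Gamma(\cF')$.

\begin{lemma}\label{basis}
For each $J$, let $a$ and $a'$ run over homogeneous sections extending bases of $\cF_{y(J)}$ and $\cF'_{y(J)}$. The elements $f^J\cdot a\otimes a'$ form an $S$-basis of $M(\cF,\cF')$.
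\end{lemma}
\begin{proof}
By triangularity, it suffices to show that if $m\in M(\cF,\cF')$ vanishes at all $J'$ preceding $J$, then $m_J\in\varepsilon_J\cH_y$, where $y=y(J)$. Write $m=\sum_lf_l\cdot c_l$, where each $c_l$ is a product of sections. Fix a positive root $\beta$ and an $S$-linear map $\psi:\cH_y\to S$. We show that $\psi(m_J)$ is divisible by the power of $\beta$ in $\varepsilon_J$.

If $s_\beta y<y$, apply Lemma \ref{divide} to $\sum_l\psi(c_{l,y})f_l$. If $x=s_\beta y>y$, lift $\psi\phi_{xy}$ to a map $\psi':\cH_x\to S$. The elements $b_l=\psi(c_{l,y})$ and $b'_l=\psi'(c_{l,x})$ are congruent modulo $\beta$. Apply Lemma \ref{divide} to
$$\sum_l\Bigl(\frac{b_l+b_l'}2+\frac{b_l-b'_l}{2\beta}(y^{-1}\beta)^{(n)}\Bigr)f_l.$$
Its value at $J'$ is $\psi(m_{J'})$ if $y(J')=y$, and $\psi'(m_{J'})$ if $y(J')=x$.
\end{proof}

A \emph{grid} is a product $\Lambda=\prod_i\Lambda_i$ of nonempty finite sets of positive numbers. It defines a base $R$ with $g_i=\prod_{c\in\Lambda_i}(\alpha_i-c)$, and we view its points as elements of $V^*$. No root vanishes on $\Lambda$. So Lemma \ref{basis} gives
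$$E(\cF,\cF';\Lambda):=R\otimes_SM(\cF,\cF')=\bigoplus_{t\in\Lambda}\ \bigoplus_J\cH_{y(J)}(t).$$
We filter this space by the images of the elements of degree at most $k$. Put $E^w_{u,v}(\Lambda)=E(\cL^u,\cL^v;\Lambda)$. It is zero unless $u,v\leq w$.

Order the pairs $(t,J)$ first by decreasing lexicographic order on $t$, and then by precedence of $J$. Choose $L\in\cA_\bi$ with $\mu_1\gg\mu_2\gg\cdots\gg c_1\gg\cdots\gg c_n$. The values $L_J(t)$ then strictly decrease along this order. Define
$$q_\tau(m,m')=\sum_{t,J}\frac{e^{\tau L_J(t)}}{e_J(t)\prod_ig_i'(t_i)}\,\langle m_{t,J},m'_{t,J}\rangle,$$
using the tensor product form on $\cH_{y(J)}(t)$.

\begin{thm}\label{triple}
The form $q_\tau$ on $E^w_{u,v}(\Lambda)$ is polarized for all $u,v$ and all $\tau>0$.
\end{thm}
\begin{proof}
We treat all $u,v\leq w$ and all subgrids of $\Lambda$ together, with the same $L$. This is a finite family of spaces.

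Multiply the basis in Lemma \ref{basis} by the Newton polynomials
$$n_t=\prod_i\ \prod_{c\in\Lambda_i,\ c>t_i}(\alpha_i-c),\qquad t\in\Lambda.$$
This gives a filtered basis which is triangular for our order on the pairs $(t,J)$. So the filtration induced on $\cH_{y(J)}(t)$ as in Lemma \ref{split} is its own filtration raised by $j=\deg n_t+\deg\varepsilon_J$. The sign of $e_J(t)\prod g_i'(t_i)$ is $(-1)^j$. By Theorem \ref{local}(b), (F2) and Lemma \ref{split}, all spaces in the family are polarized for large $\tau$.

Suppose that the theorem fails, and let $\tau_0>0$ be the largest value at which some space in the family is not polarized. Among the failures at $\tau_0$, choose one with the smallest grid, then in the lowest degree $k$, and then with the smallest $\ell(u)+\ell(v)$. Call the grid $\Lambda$ again, and put $E=E^w_{u,v}(\Lambda)$.

By (\ref{loc}), $E^w_{e,e}(\Lambda)$ is $H_\bi$ with the form $q_{\tau L}$. It is polarized by Theorem \ref{chain}. So we may assume by symmetry that $su<u$ for a simple reflection $s$. By Theorem \ref{local}(c), there is an orthogonal decomposition
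$$\tilde E:=E(\theta_s\cL^u,\cL^v;\Lambda)=E^w_{su,v}(\Lambda)\oplus\bigoplus_{z>su}E^w_{z,v}(\Lambda)\otimes U_z,$$
where $U_z$ lies in degree $k_z\geq1$ and has sign $(-1)^{k_z}$. Hence $\tilde E$ is polarized for $\tau>\tau_0$. By our choice of failure, it is polarized up to degree $k$ at $\tau_0$. Lemma \ref{theta} gives maps $r:\tilde E\to E$ and $g:E\to\tilde E$, adjoint for every $\tau$, with
$$r(\tilde F_j)=F_j,\qquad g(F_j)\subset\tilde F_{j+1},\qquad rg=\alpha_s.$$
By (F3), there is a nonzero $a\in F_k$ which is $q_{\tau_0}$-orthogonal to $F_k$. Its class in $\gr_kE$ is nonzero, since $k$ is minimal.

Suppose first that $\alpha_s$ takes a single value $c$ on $\Lambda$. For $\tau>\tau_0$, Lemma \ref{norm} gives a preimage $b_\tau\in\gr_k\tilde E$ of the class of $a$ with $c|b_\tau|_\tau^2\leq|a|_\tau^2$. As $\tau\to\tau_0$, the right side tends to zero, while the norms on $\gr_k\tilde E$ converge to a norm. So $b_\tau\to0$. This is impossible, because every $b_\tau$ maps to the same nonzero class.

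Suppose next that $\alpha_s$ takes at least two values, and work at $\tau_0$. The element $ga$ lies in $\tilde F_{k+1}\cap\tilde F_k^\perp$, so (F3) gives $(-1)^k\tilde q(ga,ga)\leq0$. Let $c$ be any value of $\alpha_s$. Let $a'$ be the restriction of $a$ to the subgrid where $\alpha_s\neq c$, and let $q'$ be the form for that subgrid. Then
$$\tilde q(ga,ga)=q(a,\alpha_sa)=q\bigl(a,(\alpha_s-c)a\bigr)=q'(a',a').$$
We have $a'\in P_k$, because $(\alpha_s-c)F_{k-1}\subset F_k$. The form $q'$ is polarized, since the subgrid is smaller. Hence $a'=0$. Using two different values of $c$, we get $a=0$, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The element $m=1_u\otimes1_v$ lies in $F_0$, so $q_\tau(m,m)\geq0$ for all $\tau>0$ by Theorem \ref{triple}. Let $\tau\to0$. By (\ref{unit}) and (\ref{formula}), we obtain
$$\int_Rp^w_{u,v}=\sum_{t\in\Lambda}\frac{p^w_{u,v}(t)}{\prod_ig_i'(t_i)}\geq0$$
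for every grid. Take $|\Lambda_i|=d_i+1$ and shrink the grid to the origin. The left side converges to the coefficient of $\prod_i\alpha_i^{d_i}$ in $p^w_{u,v}$. Since the $d_i$ are arbitrary, all coefficients are nonnegative.
\end{proof}

\section{Concluding remark}

Lee \cite{Lee16} refined the CSM coefficients of Schubert cells by numbers $f(w,v,u)$, which are sums of Bott-Samelson constants and equal $p^w_{u,v}$ when $\ell(w)=\ell(u)+\ell(v)$. Theorem \ref{main1} gives their sign in this degree for every Coxeter group. We do not prove their expected nonnegativity when $\ell(w)>\ell(u)+\ell(v)$. That question is a form of Kumar's conjecture on CSM classes of Richardson cells \cite{Kum22,FGX22}.

Section 6 uses the ring $B_\bi$ only through Theorem \ref{chain} and the triangular basis of Lemma \ref{basis}. It would be interesting to know which other classes, in particular which components of CSM classes, are represented by modules with these two properties.

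\end{document}
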